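\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Zb}{\overline{\mathbb{Z}}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Nm}{\operatorname{N}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\title{On the degree and size of solutions of polynomial systems in algebraic integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
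Consider polynomial equations in $n$ variables, of degree at most $d$, with integer coefficients bounded by $H$. We prove that if they are solvable in algebraic integers, then they have such a solution whose degree and conjugates are bounded by $H^{d^{O(n)}}$. Both bounds are optimal up to the constant in the exponent. We also show that Hilbert's tenth problem over the ring of all algebraic integers can be decided in single exponential time.
\end{abstract}

\section{Introduction}

Let $f_1,\dots,f_m\in\Z[x_1,\dots,x_n]$ and let $\Zb$ be the ring of all algebraic integers. Rumely \cite{Rum86} proved that an absolutely irreducible affine variety has a point over $\Zb$ as soon as it has an integral point over the algebraic closure of every non-archimedean completion. He deduced that the solvability of $f_1=\dots=f_m=0$ in $\Zb^n$ is decidable. We study the quantitative questions that this theorem raises. How large must the degree and the conjugates of the simplest solution be, in terms of the number of variables, the degrees and the coefficients of the system? How fast can one decide whether a solution exists?

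The local-global principle goes back to Skolem \cite{Sk}, and Cantor and Roquette \cite{CR} established it for unirational varieties. Further proofs and extensions of Rumely's theorem are given in \cite{MB} and \cite{GPR}. Ullmo \cite{Ul} and Autissier \cite{Au} used Arakelov theory to produce integral points of controlled height. The Fekete--Szeg\H{o} theorem on curves (see \cite{Rum13}, and \cite{QY} for a recent refinement) allows one to confine their conjugates. Bounds for the degree of an integral point were obtained by Mikkelsen \cite{Mi} for arithmetic surfaces, and by Ern\'e \cite{Er} for the complement of a horizontal hypersurface in projective space. As far as we know, no bound for the degree in terms of $n$, $d$ and $H$ has been given for a general system.

We follow the general plan of \cite{Rum86} and \cite{MB}: pass to a curve, construct at each bad place a function whose zeros are integral, and glue these functions. To make the first step quantitative, we deform one linear section of the variety into another and read the resulting curve off the Chow form. The second step usually rests on the compactness of the group of local points of the Jacobian. We replace it by a count of divisors and an explicit moving lemma, so that no regular or semistable model is needed. For the last step we use the patching method of \cite{FS} and \cite{Rum13}, with a tolerance which depends only exponentially on the depth of the coefficient being patched. This leads to the following bounds.

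\begin{theorem}\label{main}
There is an effective absolute constant $c$ with the following property. Let $d,H\ge2$ and let $f_1,\dots,f_m\in\Z[x_1,\dots,x_n]$ have degree at most $d$ and coefficients of absolute value at most $H$. If $f_1,\dots,f_m$ have a common zero in $\Zb^n$, then they have a common zero $\xi\in\Zb^n$ such that
$$[\Q(\xi):\Q]\le H^{d^{cn}}\qquad\hbox{and}\qquad |\sigma(\xi_j)|\le H^{d^{cn}}$$
for $1\le j\le n$ and every embedding $\sigma:\Q(\xi)\to\C$.
\end{theorem}

We do not compute $c$. Apart from its value, neither bound can be improved (see Example \ref{ex}). In particular, the degree of an integral solution may have to be doubly exponential in $n$, although a solution in $\Qb^n$ of degree at most $d^n$ always exists. For the equation $yf(x)=1$, Theorem \ref{main} gives a quantitative form of Skolem's theorem that a primitive polynomial represents a unit.

Even though a solution may be too large to write down in single exponential time, its existence can be decided within that time. We know of no earlier complexity bound for this problem, for which decision procedures are given in \cite{Rum86} and \cite{vdD}.

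\begin{theorem}\label{algo}
There is a deterministic algorithm which, given $f_1,\dots,f_m$ as in Theorem \ref{main}, decides whether they have a common zero in $\Zb^n$, with a number of bit operations polynomial in $m$, $\log H$ and $d^{n^3}$. In particular, for fixed $n$ it runs in time polynomial in $m$, $d$ and $\log H$.
\end{theorem}

Section \ref{sec:bounds} contains the proof of Theorem \ref{main}. After fixing our conventions, we reduce the problem to a curve, carry out the local constructions, and glue them. In Section \ref{sec:algo} we prove Theorem \ref{algo} and give the example which shows that our bounds have the right order.

\section{The degree and size of a solution}\label{sec:bounds}

Fix $f_1,\dots,f_m$, $d$ and $H$ as in Theorem \ref{main}. If $v$ is a place of a number field $K$, we write $K_v$ for the completion and, when $v$ is finite, $\cO_v$ for its ring of integers. We fix a $K$-embedding $\Qb\subset\Kb_v$, and we write $|\cdot|$ for the absolute value of $\Kb_v$ when $v$ is clear.

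\subsection{Conventions and auxiliary estimates}

The letter $E$ denotes a positive integer bounded by $d^{cn}$, where the absolute constant $c$ may change from one occurrence to the next.
\begin{itemize}
\item A positive number is \emph{moderate} if it is at most $H^E$. A product of $E$ moderate numbers is moderate.
\item A family of algebraic numbers is \emph{controlled} if it lies in a number field of degree at most $E$ and its affine logarithmic Weil height is at most $E\log H$. Such a family has a moderate common denominator, and its conjugates have moderate absolute values.
\item A polynomial is controlled if its degree is at most $E$ and its coefficients form a controlled family. All our polynomials have $O(n^2)$ variables. A number field is controlled if it is generated by a controlled number.
\end{itemize}
We use the elementary properties of heights without comment (see \cite[Chapter 1]{BG}). Inverses of nonzero controlled numbers and roots of nonzero controlled univariate polynomials are controlled. Over a controlled field, so are sums and products of $E$ controlled polynomials, and determinants of size $E$ with controlled entries. Hence a solvable linear system of size $E$ with controlled coefficients has a controlled solution, and its kernel has a controlled basis. A controlled field has moderate discriminant, and its ring of integers has a controlled $\Z$-basis. These rules are nested only a bounded number of times, so the constants remain absolute.

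Let $K$ be a controlled field, let $F\in K[s,y]$ be controlled, absolutely irreducible and monic in $y$, and let $C$ be the smooth projective model of $\{F=0\}$. Its genus is at most $E$. A function on $C$ is controlled if it is a quotient $A(s,y)/A_0(s)$ of controlled polynomials. A point $P\in C(\Qb)$ is controlled if $s(P)$ is controlled or infinite. The next lemma is a weak form of the effective Riemann--Roch theorem (see \cite{Co}, \cite{Sch}).

\begin{lemma}\label{RR}
\begin{enumerate}
\item Controlled points are rational over controlled fields. A nonzero controlled function has at most $E$ zeros and poles. These points are controlled, and so is every finite value of the function at a controlled point.
\item If $D$ is a $K$-rational divisor which is a signed sum of at most $E$ controlled points, then $L(D)$ has a controlled basis over $K$.
\item If $f,t\in K(C)$ are controlled and $t$ is not constant, the coefficients of the characteristic polynomials of $f$ over $K(t)$ and over $\Q(t)$ are quotients of controlled polynomials in $t$.
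\end{enumerate}
\end{lemma}

\begin{proof}
By the quantitative Eisenstein theorem \cite[Section 6]{BB}, the first $E$ coefficients of a Puiseux expansion of $y$ at a controlled point are controlled. Together with taking norms to $K(s)$, this gives (1).

For (2), let $A_0\in K[s]$ be the product of the discriminant of $F$ and a controlled polynomial which clears the poles allowed by $D$ over finite values of $s$. Every element of $L(D)$ has the form $A/A_0$ with $\deg A\le E$. Membership in $L(D)$ is given by at most $E$ linear conditions on $A$, read from the first $E$ Puiseux coefficients at $E$ controlled points. Each condition has its coefficients in a controlled extension of $K$, so it splits into controlled conditions over $K$.

For (3), the irreducible relation between $f$ and $t$ has degree at most $E$ and is found by solving a controlled linear system. It remains to take a power and a norm.
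\end{proof}

By (3), if a controlled function $f$ is regular outside the poles of a controlled function $t$, then $qf$ is integral over $\Z[t]$ for some moderate integer $q$.

\subsection{A pencil of linear sections}

Let $X\subset\A^n$ be an irreducible component over $\Qb$ of $\{f_1=\dots=f_m=0\}$, of dimension $r$ and degree $\delta$. For $0\le i\le r$, let $u_i=(u_{i0},\dots,u_{in})$ be a group of variables, viewed as the affine function $u_i(x)=u_{i0}+\sum_{j\ge1}u_{ij}x_j$. Put $\be=(1,0,\dots,0)$ and $U=(u_1,\dots,u_r)$.

The Chow form $\Phi(u_0,U)$ of $X$ is homogeneous of degree $\delta$ in each group and is symmetric in the groups up to sign. It vanishes whenever $u_0,\dots,u_r$ have a common zero on $X$. If $\Phi(\be,U)\ne0$, then $X_U=X\cap\{u_1=\dots=u_r=0\}$ consists of $\delta$ points counted with multiplicity, and
\begin{equation}\label{poisson}
\Phi(u_0,U)=\Phi(\be,U)\prod_{P\in X_U}u_0(P).
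\end{equation}
By B\'ezout's inequality, $\delta\le d^n$ and $X$ has at most $d^n$ conjugates. By the arithmetic B\'ezout inequality \cite[Section 1.2 and Corollary 2.11]{KPS}, the projective height of $\Phi$ is at most $E\log H$. We normalize one coefficient of $\Phi$ to be $1$. Then $\Phi$ is controlled and is defined over a controlled field $K$.

Let $\Phi^+$ be the sum of the terms of $\Phi$ that involve $u_{00}$. For a finite place $v$, let $|\cdot|_v$ denote the largest absolute value of the coefficients of a polynomial.

\begin{lemma}\label{criterion}
Let $v$ be a finite place of $K$.
\begin{enumerate}
\item If $U$ has $v$-integral entries, $\Phi(\be,U)\ne0$ and $|\Phi^+(\cdot,U)|_v=|\Phi|_v$, then $X_U$ contains a $v$-integral point.
\item $X(\Kb_v)$ contains an integral point if and only if $|\Phi^+|_v=|\Phi|_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Scale $\Phi$ so that $|\Phi|_v=1$. In (1), the reduction of $\Phi(\cdot,U)$ involves $u_{00}$. By \eqref{poisson} and Gauss's lemma, the same holds for one of the linear forms $u_0(P)$, scaled to have norm $1$. This means that $P$ is integral.

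If $|\Phi^+|_v=1$, a sufficiently general integral $U$ over $\Kb_v$ satisfies the hypotheses of (1). Conversely, let $\xi\in X(\Kb_v)$ be integral. The substitution $u_{i0}=-\sum_{j\ge1}u_{ij}\xi_j$, for $0\le i\le r$, annihilates $\Phi$, and therefore also its nonzero reduction. So the reduction involves some $u_{i0}$ and, by symmetry, it involves $u_{00}$.
\end{proof}

We call $X$ \emph{locally solvable} if $|\Phi^+|_v=|\Phi|_v$ for every finite place $v$ of $K$. This property is preserved when $K$ is enlarged.

\begin{proposition}\label{curve}
Assume that $X$ is locally solvable and $r\ge1$. After enlarging $K$ to a controlled totally imaginary field, there exist a curve $C$ as in Lemma \ref{RR} and controlled functions $x_1,\dots,x_n\in K(C)$ with the following properties.
\begin{enumerate}
\item $x=(x_1,\dots,x_n)$ is a rational map from $C$ to $X$.
\item The map $x$ is regular on the set $\cQ=s^{-1}(\{0,1\})$, whose points have degree at most $\delta$ over $K$.
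\item For every finite place $v$ of $K$, there is $Q\in\cQ$ such that $x(Q)$ is $v$-integral.
\end{enumerate}
\end{proposition}

\begin{proof}
Adjoin to $K$ the roots of unity of order $(\delta+1)(\delta+2)$. One of $\delta+1$ and $\delta+2$ is prime to any given characteristic, so every residue field of $K$ now has more than $\delta$ elements.

Choose $U_0$ and a linear form $\ell(x)$, with integer entries bounded by $E$, such that $\Phi(\be,U_0)\ne0$ and $\ell$ takes $\delta$ distinct values on $X_{U_0}$. This only requires avoiding the zeros of a nonzero polynomial of degree at most $E$. Consider the controlled polynomial
$$F(U,y)=\frac{\Phi(y\be-\Phi(\be,U)\ell,\,U)}{\Phi(\be,U)}=\prod_{P\in X_U}\big(y-\Phi(\be,U)\ell(P)\big).$$
It is separable in $y$. It is irreducible over $\Qb$, because $\{(x,U)\mid x\in X_U\}$ is a vector bundle over $X$.

Let $a_0$ be a moderate common denominator for the points of $X_{U_0}$. For each $v\mid a_0$, the reduction of $\Phi^+$, normalized by $|\Phi|_v$, is nonzero and has degree at most $\delta$ in each entry of $U$. So there is a residue class of matrices $U$ modulo $v$ on which $|\Phi^+(\cdot,U)|_v=|\Phi|_v$. By the Chinese remainder theorem, one matrix $U'$ over $\cO_K$ lies in all these classes. After reduction modulo $a_0\cO_K$, it is controlled.

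We take $U_1=U'+a_0M$, where $M$ is an integer matrix with entries bounded by $E$, in such a way that $\Phi(\be,U_1)\ne0$, the polynomial $F(U_1,y)$ is separable, and
$$F(s,y):=F(U_s,y),\qquad U_s=U_0+s(U_1-U_0),$$
is absolutely irreducible. To do so, it suffices to see that each condition is implied by the nonvanishing of a nonzero polynomial in $U_1$ of degree at most $E$. This is clear for the first two.

For the third, regard $U_1$ as a matrix of indeterminates. Then $F(s,y)$ is irreducible over $\Qb(U_1)$, since $\Qb(s,U_1)=\Qb(s,U_s)$. The curve it defines has a smooth rational point over $s=0$, so it is absolutely irreducible. By the effective Noether theorem (see \cite{Rup}, \cite{Ka}), a bivariate polynomial of degree at most $D$ in characteristic zero is absolutely irreducible of degree $D$ if and only if it does not annihilate all members of a fixed set of forms of degree at most $D^2$ in its coefficients. One of these forms gives the required polynomial.

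Finally, let $x_j$ be the quotient of $\partial\Phi/\partial u_{0j}$ by $\partial\Phi/\partial u_{00}$, evaluated at $(y\be-\Phi(\be,U_s)\ell,\,U_s)$. By \eqref{poisson}, $x$ maps the fibre over $s$ onto $X_{U_s}$ whenever $\Phi(\be,U_s)\ne0$ and $F(s,y)$ is separable in $y$. This gives (1) and (2). If $v\nmid a_0$, every point over $s=0$ satisfies (3). If $v\mid a_0$, some point over $s=1$ does, by Lemma \ref{criterion}.
\end{proof}

\subsection{Local properties}

We keep the data of Proposition \ref{curve} and denote by $\gamma$ the genus of $C$. The following objects exist by the Riemann--Roch theorem and Lemma \ref{RR}.

\begin{notation}\label{notation}\
\begin{itemize}
\item $Z$ is a reduced $K$-rational divisor of controlled points, with $2\gamma+2\le\deg Z\le E$. It contains the poles of $x_1,\dots,x_n$ and is disjoint from $\cQ$. We write $L_k=L(kZ)$.
\item $z\in L_1$ is a controlled function with polar divisor $Z$, scaled so that $z(Q)\in\Zb$ for all $Q\in\cQ$. We put $x_0=z$ and $\langle z\rangle=\max\{1,|z|\}$.
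\item $\cA$ is the $K$-algebra of functions on $Z$. It is a product of at most $E$ controlled fields, and $\cO_\cA$ is its maximal order. For finite $v$, we put $\cO_{\cA,v}=\cO_\cA\otimes_{\cO_K}\cO_v$. These are the elements of $\cA\otimes_KK_v$ of absolute value at most $1$ on $Z$.
\item $\lambda_k:L_k\to\cA$ is the map $f\mapsto(f/z^k)|_Z$, with kernel $L_{k-1}$. The map $\psi:\cA\to L_2$ is a $K$-linear right inverse of $\lambda_2$ which sends a controlled $\Z$-basis of $\cO_\cA$ to controlled functions.
\item $\beta_1,\dots,\beta_e$ is a controlled basis of $L_1$ over $\Q$.
\item $a\ge2$ is a moderate integer such that the functions $ax_j$, $a\beta_i$ and $a\psi(\eta)$, for $\eta\in\cO_\cA$, are integral over $\Z[z]$. The set of places of $K$ dividing $a$ is denoted by $S$.
\item For $v\in S$, $W_v$ is the set of points of $C(\Kb_v)$ at which some $x_j$, $0\le j\le n$, has a pole or has absolute value greater than $1$. It contains $Z$ and is stable under the Galois group of $K_v$.
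\end{itemize}
\end{notation}

If $f\in L_k$ is integral over $\Z[z]$, the $i$-th coefficient of its characteristic polynomial lies in $\Z[z]$ and has degree at most $ik$. Therefore, at every finite place,
\begin{equation}\label{integral}
|f|\le\langle z\rangle^k .
\end{equation}

The goal of this subsection is to construct a function without zeros in $W_v$, and to measure how much it can be perturbed.

\begin{proposition}\label{local}
There is a moderate multiple $b$ of $a$ such that, for every $v\in S$, there exist a positive integer $N_v\le\#(\cO_v/b)^E$ and a function $h_v\in L_{N_v}\otimes_KK_v$ with the following property. If $N\ge2$ is a multiple of $N_v$ and $g_v=h_v^{N/N_v}$, then:
\begin{enumerate}
\item $|g_v|\ge\langle z\rangle^N$ on $W_v\setminus Z$;
\item $1\le|\lambda_N(g_v)|\le|b|^{-N}$ on $Z$;
\item for $0\le j\le N-2$ and $\eta\in b^{j+1}\cO_{\cA,v}$, there is $f\in L_{N-j}\otimes_KK_v$ such that $\lambda_{N-j}(f)=\eta\,\lambda_N(g_v)$ and $|f|<|g_v|$ on $W_v\setminus Z$.
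\end{enumerate}
\end{proposition}

We first attach some data to each point $Q\in\cQ$. These data do not depend on $v$. Let $K'=K(Q)$, let $R$ be the ring of functions in $K'(C)$ that are regular outside $Q$, and let $\mu=2\gamma+2$.

\medskip\noindent\emph{Coordinates.}
Choose controlled $t,w\in R$ with poles of order $\mu$ and $\mu+1$. After multiplying both by a controlled constant, they satisfy a relation
\begin{equation}\label{weier}
w^\mu=t^{\mu+1}+\sum_{i\mu+j(\mu+1)<\mu(\mu+1)}c_{ij}t^iw^j .
\end{equation}
The function $x_j-x_j(Q)$ vanishes at the only pole of $t$. So each non-leading coefficient of its characteristic polynomial over $K'(t)$ has the form
\begin{equation}\label{coef}
\frac{t^{-1}A(t^{-1})}{1+t^{-1}B(t^{-1})}
\end{equation}
with $A$ and $B$ controlled. Replace $(t,w)$ by $(q^\mu t,q^{\mu+1}w)$ for a suitable moderate integer $q$. We may then assume that the $c_{ij}$ and the coefficients of all these $A$ and $B$, for $0\le j\le n$, lie in $a\Zb$.

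Put $t_1=t$. Choose controlled $t_2,\dots,t_\mu\in R$ with the least possible pole order in each nonzero residue class modulo $\mu$, and scale them to be integral over $\Z[t]$. Then $1,t_2,\dots,t_\mu$ is a basis of $R$ over $K'[t]$, with a controlled multiplication table.

\medskip\noindent\emph{A kernel.}
The elements $\Delta_i=1\otimes t_i-t_i\otimes1$ generate the ideal $I$ of the diagonal in $R\otimes_{K'}R$. This ideal is invertible, since $C$ is a smooth curve. Write $1=\sum_i\kappa_i\Delta_i$ with $\kappa_i\in I^{-1}$. Then the elements $\kappa_{ij}=\kappa_i\Delta_j$ of $R\otimes R$ solve the system
\begin{equation}\label{kernel}
\kappa_{ij}\Delta_l=\kappa_{il}\Delta_j\quad(1\le i,j,l\le\mu),\qquad\sum_i\kappa_{ii}=1 .
\end{equation}
This is a linear system of size $E$ over the polynomial ring $K'[t\otimes1,1\otimes t]$, with controlled coefficients. By Hermann's bound \cite[Section 3]{As}, a solvable system of $p$ linear equations with coefficients of degree at most $D$ in two variables has a solution of degree at most $(2pD)^4$. Hence we can fix a controlled solution $(\kappa_{ij})$ of \eqref{kernel}.

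\medskip\noindent\emph{Interpolation on $Z$.}
Choose a controlled $\theta\in R$ which vanishes on $Z$ and satisfies $(\theta z)|_Z=1$. Choose also a $K$-linear map $\chi:\cA\to R$, controlled in the same sense as $\psi$, with $\chi(\eta)|_Z=\eta$. We may take all these functions in $L(E_0Q)$, where $E_0=2\deg Z+2\gamma$.

\medskip
Since $\#\cQ\le E$, there is a moderate multiple $b_0$ of $a$ with the following two properties for every $Q\in\cQ$. Each $b_0\kappa_{ij}$ is a polynomial over $\Zb$, of degree at most $E$, in the $t_l\otimes1$ and $1\otimes t_l$. The function $b_0\theta$ and the functions in $b_0\chi(\cO_\cA)$ are integral over $\Z[t]$.

Now fix $v\in S$ and a point $Q\in\cQ$ at which $x_0,\dots,x_n$ are $v$-integral. Let $K'_v=K'K_v$ and
$$V=\{P\in C(\Kb_v)\setminus\{Q\}\mid |t(P)|\le1\}.$$

\begin{lemma}\label{gauss}
The Gauss norm of $\Kb_v(t)$ has a unique extension $\|\cdot\|$ to $\Kb_v(C)$. If $f\ne0$ is defined over a finite extension $K''$ of $K'_v$, then $\|f\|\in|K''^*|$. Moreover:
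\begin{enumerate}
\item $W_v\subset V$ and $\|z\|\le1$;
\item if $f$ has no pole in $V$, then $|f|\le\|f\|$ on $V$;
\item if $\|f-1\|<1$, then $f$ has equally many zeros and poles in $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any extension of the Gauss norm, \eqref{weier} shows that the residue of $w$ satisfies $\bar w^\mu=\bar t^{\,\mu+1}$. This equation is irreducible of degree $\mu=\deg t$. So the extension is unique, and $1,w,\dots,w^{\mu-1}$ is an orthonormal basis over $K''(t)$. This proves the first two assertions.

The functions \eqref{coef} have Gauss norm less than $1$, and they have absolute value less than $1$ wherever $|t|>1$, including $t=\infty$. Thus $\|x_j-x_j(Q)\|<1$, and $|x_j-x_j(Q)|<1$ outside $V$. This gives (1).

In (2), the $i$-th coefficient of the characteristic polynomial of $f$ over $\Kb_v(t)$ has Gauss norm at most $\|f\|^i$ and has no pole in the closed unit disc. It is therefore bounded by $\|f\|^i$ on that disc, which gives (2).

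In (3), the norm of $f$ to $\Kb_v(t)$ has reduction $1$. So it has equally many zeros and poles in the closed unit disc.
\end{proof}

Note that $|t_i|\le1$ on $V$ and $\|t_i\|\le1$. We say that $P,P'\in V$ are \emph{close} if $|t_i(P)-t_i(P')|\le|b_0|^2$ for all $i$. The next lemma shows that the difference of two close points is principal on $V$.

\begin{lemma}\label{moving}
If $P,P'\in V$ are close, there is a function $\phi$, defined over $K'_v(P,P')$ and with at most $E$ zeros, such that $\dv(\phi)|_V=P'-P$ and $\phi$ has no pole outside $V\cup\{Q\}$.
\end{lemma}

\begin{proof}
We may assume $P\ne P'$. By \eqref{kernel}, the function
$$k_i=\frac{\kappa_{ij}(P,\cdot)}{t_j-t_j(P)}$$
does not depend on $j$. The $t_j$ embed $C\setminus\{Q\}$ in affine space, so $k_i$ has at most a simple pole at $P$, a pole of order at most $E$ at $Q$, and no other pole. Taking $j=1$, we get $\|k_i\|\le|b_0|^{-1}$. Define
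$$\phi=\sum_ik_i\cdot(t_i-t_i(P'))=1+\sum_ik_i\cdot(t_i(P)-t_i(P')),$$
where the equality follows from $\sum_i\kappa_{ii}=1$. The first expression shows that $\phi(P')=0$. The second shows that $\|\phi-1\|\le|b_0|<1$. Since $\phi$ has at most one pole in $V$, located at $P$, Lemma \ref{gauss}(3) gives $\dv(\phi)|_V=P'-P$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
We take $b=\delta!\,b_0^{\delta E_0+2}$ and put $\nu=\#(\cO_v/b_0)\ge2$. Let $N_0\le E$ be a positive integer, to be chosen below. By the Riemann--Roch theorem, for every $i\ge0$ there is an effective divisor $D_i$ of degree $\gamma$ over $K'_v$ with
$$D_i\sim iN_0\big(Z-(\deg Z)Q\big)+\gamma Q .$$

Let $P\in V$ be a point of some $D_i$. Each $t_l(P)$ is a root of a monic polynomial of degree $\gamma$ over the ring of integers of $K'_v$. There are at most $\nu^E$ such polynomials modulo $b_0^{2\gamma}$; fix a representative of each class. Then $t_l(P)$ lies within $|b_0|^2$ of a root of one of the representatives. So these points $P$ fall into at most $\nu^E$ classes of mutually close points, and each $D_i$ has at most $\gamma$ of them. By the pigeonhole principle, there are $i<i'\le\nu^E$ such that
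$$D_i|_V=\sum_lP_l,\qquad D_{i'}|_V=\sum_lP'_l,$$
with $P_l$ close to $P'_l$ for every $l$.

Put $N'=(i'-i)N_0$. Take a function with divisor $D_{i'}-D_i-N'Z+N'(\deg Z)Q$ and divide it by the functions that Lemma \ref{moving} attaches to the pairs $P_l,P'_l$. The quotient has at most $E$ poles $P$ outside $V\cup\{Q\}$, counted with multiplicity. We remove each of them by multiplying by $t-t(P)$, which has no zero in $V$. The resulting function $h$ satisfies $\dv(h)|_V=-N'Z$ and has no pole outside $V\cup\{Q\}$. Its order at $Q$ is at least $N'\deg Z-E_1$, where $E_1\le E$ does not depend on $N_0$. We choose $N_0\ge E_1$. Then $h\in L_{N'}\otimes_K\Kb_v$ vanishes at $Q$ to order at least $N'$.

The function $h$ is defined over the field $K''$ generated over $K'_v$ by the points of $D_i+D_{i'}$, and $[K'':K_v]\le\delta\,(2\gamma)!\le\nu^E$. Scale it over $K''$ so that $\|h\|=1$. The functions $1/h$, $z^{N'}/h$ and $\theta^{N'}h$ have no pole in $V$, and the last one equals $\lambda_{N'}(h)$ on $Z$. Hence Lemma \ref{gauss} gives
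\begin{equation}\label{hbounds}
|h|\ge\langle z\rangle^{N'}\ \hbox{ on }W_v\setminus Z,\qquad 1\le|\lambda_{N'}(h)|\le|b_0|^{-N'}\ \hbox{ on }Z .
\end{equation}
Let $h_v$ be the norm of $h$ from $K''$ to $K_v$, and let $N_v=N'[K'':K_v]\le\nu^E$. The conjugates of $h$ also satisfy \eqref{hbounds}, because $W_v$ and $Z$ are Galois stable. This proves (1) and (2), even with $b_0$ in place of $b$. Moreover, $g_v$ vanishes to order at least $N/\delta$ at every conjugate of $Q$ over $K_v$.

We prove (3). Suppose first that $(j+1)E_0\le N/\delta$. Let $\phi$ be the average of the $[K'_v:K_v]$ conjugates of $\theta^j\chi(\eta)$ over $K_v$. Its poles are conjugates of $Q$ and have order at most $(j+1)E_0$. Also $(z^j\phi)|_Z=\eta$, and on $W_v$ we have $|\phi|\le|\delta!|^{-1}|b/b_0|^{j+1}<1$. So $f=\phi g_v$ has the required properties.

Otherwise $N<\delta E_0(j+1)$, and we take $f=z^{N-j-2}\psi(\eta\,\lambda_N(g_v))$. Since $\eta\,\lambda_N(g_v)\in b^{j+1}b_0^{-N}\cO_{\cA,v}$, inequality \eqref{integral} gives
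$$|f|\le|a|^{-1}|b|^{j+1}|b_0|^{-N}\langle z\rangle^N\le|b_0|\,\langle z\rangle^N<|g_v|$$
on $W_v\setminus Z$.
\end{proof}

\subsection{Construction of the solution}

We now glue the functions $g_v$. The first step is to match their leading coefficients with a global unit.

\begin{lemma}\label{unit}
There exist a moderate even common multiple $N$ of the $N_v$, a moderate number $B_0$ and a unit $\omega$ of $\cO_\cA[1/a]$ such that
$$\omega/\lambda_N(g_v)\in1+b\,\cO_{\cA,v}\quad\hbox{for all }v\in S,$$
and all complex conjugates of $\omega$ have absolute value between $B_0^{-N}$ and $B_0^N$.
\end{lemma}

\begin{proof}
The integer $N_1=2\prod_{v\in S}N_v$ is moderate, since $\prod_{v\in S}\#(\cO_v/b)\le b^{[K:\Q]}$. Let $M$ be one of the fields of which $\cA$ is the product. Let $k$ be its degree and $D$ the absolute value of its discriminant. Let $\mathfrak a$ be the fractional ideal of $M$ which is generated above each $v\in S$ by $\lambda_{N_1}(h_v^{N_1/N_v})$ and is trivial elsewhere. By Proposition \ref{local}(2), $b^{-N_1k}\le\Nm\mathfrak a\le1$.

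By Minkowski's theorem, each $\mathfrak a^i$ contains an element $\alpha_i\ne0$ whose conjugates are at most $(\sqrt D\,\Nm\mathfrak a^i)^{1/k}$ in absolute value. Since $|\Nm\alpha_i|\ge\Nm\mathfrak a^i$, they are also at least $(\Nm\mathfrak a^i)^{1/k}/\sqrt D$. The ideal $\alpha_i\mathfrak a^{-i}$ is integral of norm at most $\sqrt D$, and there are at most $D^{k/2}$ such ideals. So two of them coincide, say for $0\le i<i'\le D^{k/2}$. Put $p_M=i'-i$. Then $\omega_M=\alpha_{i'}/\alpha_i$ generates $\mathfrak a^{p_M}$, and its conjugates lie between $(bD)^{-N_1p_M}$ and $(bD)^{N_1p_M}$ in absolute value.

Take $N=N_1\cdot\#(\cO_\cA/b)^*\cdot\prod_Mp_M$, which is moderate. Let $\omega$ have component $\omega_M^{N/(N_1p_M)}$ in $M$. Then $\omega/\lambda_N(g_v)$ is a unit of $\cO_{\cA,v}$ raised to the power $\#(\cO_\cA/b)^*$, so it is congruent to $1$ modulo $b$.
\end{proof}

Fix $N$ and $\omega$ as in Lemma \ref{unit}. For an infinite place $v$ we have $K_v=\C$ and $\cA\otimes_KK_v=\C^Z$. We write $|\eta|$ for the maximum norm on this space. Choose $\epsilon\in\C^Z$ with $\epsilon^{N/2}=\omega$, and put
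$$h_v=\psi(\epsilon),\qquad g_v=h_v^{N/2}.$$
Then $\lambda_N(g_v)=\omega$, and the entries of $\epsilon$ and their inverses are at most $B_0^2$ in absolute value.

There is a moderate $B_1\ge\max\{b,B_0^2\}$ such that, at every infinite place and wherever $|z|\ge B_1$,
\begin{equation}\label{arch}
|\psi(\eta)|\le B_1|\eta|\,|z|^2,\qquad a^2\sum_i|\beta_i|\le B_1|z|,\qquad|h_v|\ge|z|^2/B_1 .
\end{equation}
The first two bounds follow from Lemma \ref{RR}(3). For the third, consider the characteristic polynomial of $h_v/z^2$ over $\C(z)$. Its coefficients are polynomials in $1/z$ of degree at most $E$, with coefficients of moderate absolute value. Its constant term takes the value $\pm\prod_{P\in Z}\epsilon(P)$ at $1/z=0$, and the inverse of this number has moderate absolute value. So, once $|z|$ exceeds a moderate bound, the inverses of its roots have moderate absolute value.

Since $\cO_\cA$ has a controlled basis, we may also assume that every element of $\cA\otimes_\Q\mathbb R$ lies within $B_1$ of $\cO_\cA$ in the maximum norm. Put $B=4B_1^8$ and, for $v$ infinite, let $W_v$ be the set where $|z|\ge B$, including $Z$.

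\begin{lemma}\label{archlemma}
Let $v$ be infinite, let $1\le j\le N-2$, and let $\eta\in\C^Z$ with $|\eta|\le B_1^{j+2}$. Then there is $f\in L_{N-j}\otimes_KK_v$ such that $\lambda_{N-j}(f)=\eta\omega$ and $|f|\le4^{-j}|g_v|$ on $W_v\setminus Z$.
\end{lemma}

\begin{proof}
Let $i=\min\{j+1,N/2\}$, so that $2i-2-j\ge0$, and take
$$f=h_v^{N/2-i}\,z^{2i-2-j}\,\psi(\eta\epsilon^i).$$
Then $f\in L_{N-j}\otimes_KK_v$ and $\lambda_{N-j}(f)=\eta\omega$. By \eqref{arch}, on $W_v\setminus Z$ we have
$$|f/g_v|\le B_1^{2i+1}|\eta|\,|z|^{-j}\le B_1^{3j+5}|z|^{-j}\le4^{-j}.\qedhere$$
\end{proof}

\begin{proposition}\label{global}
If $X$ is locally solvable, it contains a point of $\Zb^n$ whose degree over $\Q$ and whose conjugates are bounded by a moderate number.
\end{proposition}

\begin{proof}
If $r=0$, then $X$ is a controlled point, which is integral by Lemma \ref{criterion}. Assume $r\ge1$ and keep the notation above. Let $\Sigma$ consist of $S$ and the infinite places of $K$. Let $\Gamma$ be the integral closure of $\Z[1/a][z]$ in $K(C)$. It contains the $\beta_i$ and $\psi(\cO_\cA[1/a])$.

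For $j=0,\dots,N-2$, we construct $G_j\in\Gamma\cap L_N$ with $\lambda_N(G_j)=\omega$, and functions $f_{v,j}$ for $v\in\Sigma$, such that
$$\varrho_{v,j}:=G_j-g_v-\sum_{i\le j}f_{v,i}\ \in\ L_{N-j-1}\otimes_KK_v .$$
We start with $G_0=z^{N-2}\psi(\omega)$. For $v\in S$, we take $f_{v,0}$ from Proposition \ref{local}(3) with $\eta=\omega/\lambda_N(g_v)-1$. For $v$ infinite, we take $f_{v,0}=0$.

For $j\ge1$, put $\rho_v=\lambda_{N-j}(\varrho_{v,j-1})/\omega$. The ring $\cO_\cA[1/a]$ is dense in $\prod_{v\in S}\cA\otimes_KK_v$. So it contains an element $\rho$ with $\rho_v-\rho\in b^{j+1}\cO_{\cA,v}$ for all $v\in S$. After adding an element of $b^{j+1}\cO_\cA$ to $\rho$, we also have $|\rho_v-\rho|\le B_1^{j+2}$ for all infinite $v$. Set
$$G_j=G_{j-1}-z^{N-j-2}\psi(\rho\omega).$$
Take $f_{v,j}$ from Proposition \ref{local}(3) or Lemma \ref{archlemma}, with $\eta=(\rho_v-\rho)\,\omega/\lambda_N(g_v)$. This is allowed, because $\omega/\lambda_N(g_v)$ is a unit of $\cO_{\cA,v}$ for $v\in S$ and equals $1$ for $v$ infinite. Then $\lambda_{N-j}(\varrho_{v,j})=0$, as required.

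The last remainders $\varrho_{v,N-2}$ lie in $L_1\otimes_KK_v$. Approximating their coordinates in the basis $(\beta_i)$, we find $\beta\in\sum_i\Z[1/a]\beta_i$ such that the family $(\varrho_{v,N-2}-\beta)_{v\in\Sigma}$ has its $p$-adic coordinates in $a^2\Z_p$ for every $p\mid a$, and has real coordinates of absolute value at most $a^2$. Put $G=G_{N-2}-\beta$. For every $v\in\Sigma$,
$$G-g_v=\sum_{j=0}^{N-2}f_{v,j}+(\varrho_{v,N-2}-\beta).$$

We estimate this sum on $W_v\setminus Z$. If $v\in S$, the last term is at most $|a|\langle z\rangle$ by \eqref{integral}, so every term is smaller than $|g_v|$ in absolute value. If $v$ is infinite, \eqref{arch} bounds the last term by $B_1^{N/2+1}|z|^{1-N}|g_v|\le|g_v|/4$, and the other terms add up to at most $|g_v|/3$. In both cases $|G-g_v|<|g_v|$. Hence $G$ has no zero in $W_v$, for any $v\in\Sigma$.

The function $G\in K(C)$ has polar divisor $NZ$. So it has a zero $P\notin Z$, of degree at most $N\deg Z$ over $K$. Let $\xi=x(P)\in X$. Its degree over $\Q$ is moderate. We check its size at every place.
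\begin{itemize}
\item The conjugates of $P$ over $K$ are zeros of $G$, so they avoid $W_v$ for $v\in S$. Thus $\xi$ is integral at all places above $a$.
\item The norm of $G$ to $\Q(z)$ lies in $\Z[1/a][z]$. Its leading coefficient is $\Nm_{\cA/\Q}(\omega)$, which is a unit of $\Z[1/a]$. So $z(P)$ is integral over $\Z[1/a]$. By the choice of $a$, so is $\xi$.
\item All complex conjugates of $z(P)$ have absolute value less than $B$. Each $x_j$ satisfies a controlled monic equation over $\Q[z]$, so the conjugates of $\xi_j$ have moderate absolute value.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A common zero of $f_1,\dots,f_m$ in $\Zb^n$ lies on some irreducible component $X$. By Lemma \ref{criterion}, this component is locally solvable. Proposition \ref{global} then gives the required point.
\end{proof}

\section{Deciding solvability in algebraic integers}\label{sec:algo}

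By Lemma \ref{criterion} and Proposition \ref{global}, the system has a solution in $\Zb^n$ if and only if one of its irreducible components is locally solvable. We now show that this condition can be tested at all places at once, without factoring any integer.

\begin{proof}[Proof of Theorem \ref{algo}]
Chistov's algorithm \cite{Ch} lists the irreducible components over $\Qb$ of $\{f_1=\dots=f_m=0\}$, up to conjugation, in time polynomial in $m$, $\log H$ and $d^{n^2}$. For each component $X$ it returns a field of definition $K$ and a generic point. The latter consists of a presentation of $K(X)$ as a simple finite extension of a rational function field, together with the expressions of the coordinates $x_j$ in it.

Let $r=\dim X$. The substitution $u_{i0}=-\sum_{j\ge1}u_{ij}x_j$, for $0\le i\le r$, annihilates exactly the multiples of the Chow form $\Phi$. For $\delta'=1,2,\dots$, we look for a nonzero polynomial which is homogeneous of degree $\delta'$ in each group $u_i$ and is annihilated by this substitution. The first success occurs at $\delta'=\delta\le d^n$, and it gives $\Phi$ up to a scalar. Each attempt is a linear system over $K$ with at most $(\delta+1)^{(n+1)^2}=d^{O(n^3)}$ unknowns. Its size is polynomial in this number and in the size of the generic point, so it is solved within the stated time.

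Scale $\Phi$ to have coefficients in $\cO_K$. The component $X$ is locally solvable if and only if the coefficients of $\Phi^+$ and those of $\Phi$ generate the same ideal. One of these ideals contains the other, so it suffices to compare their norms. By Gauss's lemma, the norm of an ideal $(\alpha_0,\dots,\alpha_k)$ is the greatest common divisor of the coefficients of
$$\Nm_{K/\Q}\Big(\sum_i\alpha_iT^i\Big)\in\Z[T].$$
This polynomial is a determinant of size $[K:\Q]\le d^n$. Both it and the greatest common divisor are computed in polynomial time.
\end{proof}

\begin{example}\label{ex}
Let $n\ge4$ and $d\ge3$, and let $H\ge3$ be odd. Consider the system
$$x_1=H,\qquad x_{i+1}=x_i^d\quad(1\le i\le n-3),\qquad(1+x_1+x_{n-2}x_{n-1})\,x_n=1 .$$
It forces $x_{n-2}=H^k$, where $k=d^{n-3}$, and it defines an irreducible conic. If $p\mid H$, the point with $x_{n-1}=0$ is $p$-integral. If $p\nmid H$, the point with $x_{n-1}=-H^{1-k}$ is $p$-integral. So the system has a solution in $\Zb^n$.

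Let $\xi$ be any such solution and let $D=[\Q(\xi):\Q]$. The element $1+H+H^k\xi_{n-1}$ is a unit. Taking its norm, we get $(1+H)^D\equiv\pm1\pmod{H^k}$, and reduction modulo $H$ shows that the sign is $+$. Since $H$ is odd, $1+H$ has order $H^{k-1}$ modulo $H^k$. Therefore every solution in algebraic integers satisfies
$$[\Q(\xi):\Q]\ge H^{d^{n-3}-1}\qquad\hbox{and}\qquad|\xi_{n-2}|=H^{d^{n-3}} .$$
Thus both bounds of Theorem \ref{main} are optimal up to the value of $c$.
\end{example}

\end{document}
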